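\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\nG}{\nabla_{\Gamma}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumptions}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Resonances of thin wire antennas]{Resonances of thin wire antennas
built on metric graphs and infinite trees}
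\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Maxwell's equations outside a perfectly conducting network of wires
whose thickness is of order $\eps$. The network may be any finite graph with
straight edges, or a fractal tree of finite total length. We prove that the
scattering resonances converge, with their multiplicities, to the square roots
of the positive eigenvalues of the Kirchhoff Laplacian on the skeleton, and
that there are no other resonances in any fixed disc. We determine the first
correction, of order $1/|\log\eps|$, to both the frequency and the radiation
damping. Moreover, the resonant currents converge to derivatives of
eigenfunctions of the skeleton, and the network scatters a wave of order one
at these frequencies while it becomes invisible at all the others.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\R^3$ be a metric graph with straight edges. It may be any
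finite graph, or an infinite one such as a self-similar tree of finite total
length (see Assumptions~\ref{ass} and Example~\ref{extree}). Replacing each
edge $e$ by a round wire of radius $\eps r_e$, we obtain a body $W=W^\eps$,
which we regard as a perfectly conducting antenna.

The natural frequencies of the antenna are its \emph{resonances}, that is, the
complex numbers $k\ne0$ for which the problem
\begin{equation}\label{maxwell}
\curl\curl E=k^2E\ \text{ in }\R^3\setminus\overline W,\qquad
\nu\times E=0\ \text{ on }\partial W
\end{equation}
has a nonzero outgoing solution. We compare them with the \emph{frequencies}
$\omega\ge0$ of the skeleton, which are defined by
\begin{equation}\label{graph}
-f''=\omega^2f\ \text{ on the edges},\qquad
f\text{ is continuous},\quad \sum_{e\ni v}f_e'(v)=0\ \text{ at each vertex }v.
\end{equation}
Here the derivatives at $v$ point away from $v$. Put $L=\log(1/\eps)$.

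We prove that a frequency $\omega>0$ of multiplicity $p$ produces exactly $p$
resonances
\begin{equation}\label{main}
k_j=\omega+\frac{\pi z_j}{\omega L}+o\Big(\frac1L\Big),\qquad j=1,\dots,p .
\end{equation}
For small $\eps$, these numbers and their mirror images $-\bar k_j$ are the
only resonances in any fixed disc (Theorem~\ref{thmain}). The $z_j$ are the
eigenvalues of the form
\begin{equation}\label{defZ}
Z(f,g)=\lim_{\eps\to0}\iint^{(\eps)}
\frac{e^{i\omega|x-y|}}{4\pi|x-y|}
\big[\omega^2f(x)g(y)-\nG f(x)\cdot\nG g(y)\big]\,dx\,dy
\end{equation}
on the eigenspace of \eqref{graph}. Here $\nG f$ is the tangential gradient,
and $\iint^{(\eps)}$ is the integral over $\Gamma\times\Gamma$ without the
pairs of points that lie on one edge $e$ at distance less than $\eps r_e$.
Each $z_j$ has a negative imaginary part, so the rate $1/L$ is sharp. We also
identify the limits of the resonant currents and of the scattered waves
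(Theorem~\ref{thfields}).

Graph limits are well understood for waves that travel \emph{inside} a thin
network. Rubinstein and Schatzman \cite{RS} and Kuchment and Zeng \cite{KZ}
treat the Neumann Laplacian on a fattened finite graph, and Exner and Post
\cite{EP} prove convergence of its resonances when infinite leads are
attached. In \cite{PWZ}, Pinchover, Wolansky and Zelig pass to infinite trees.
Their limit is the width-weighted operator $-\rho^{-1}(\rho u')'$, where
$\rho$ is the area of the cross section, and they suggest that such
eigenvalues may help to find the frequencies of fractal antennas. The field of
an antenna, however, lies \emph{outside} the network, and this changes the
problem in three ways.
\begin{enumerate}
\item The antenna radiates. Its resonances are not real, and they obey no
min-max principle.
\item The Maxwell form is indefinite. Every wire carries an
infinite-dimensional space of closed currents, and one has to show that these
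create no further resonances.
\item The energy is spread over all distances between the radius and the
length of a wire. The small parameter is therefore $1/L$, and the areas of the
cross sections disappear from the limit: there is no weight in \eqref{graph}.
\end{enumerate}

The formal theory of thin wires is classical. Pocklington \cite{Po} and
Hall\'en \cite{Ha} derived one-dimensional integral equations for the current.
Abraham \cite{Ab} computed the frequencies and the logarithmically small
damping of a thin spheroid, and Wu and King \cite{WK} proposed conditions at
junctions. The form \eqref{defZ} is what one obtains by inserting a standing
wave into Pocklington's equation, so we do not claim it as a new prediction.
On the rigorous side, Jones \cite{Jo} and Rynne \cite{Ry} study the
one-dimensional equations of a straight wire, and Claeys \cite{Cl} justifies
Pocklington's model for a straight body in the acoustic case. To our
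knowledge, the convergence of the resonances of \eqref{maxwell} to the
spectrum of the skeleton has not been proved for a network with junctions,
even a finite one.

Our proof has two parts. Since $W$ has small capacity, retardation is a
perturbation of size $1/L$ of a selfadjoint problem, which balances the static
electric energy against the static magnetic energy. The role of capacity goes
back to Rauch and Taylor \cite{RT}, and the circuit picture is familiar in
engineering \cite{Ru}. We then dualize the selfadjoint problem. It becomes a
Rayleigh quotient for functions defined inside $W$, in which the $L^2$-norm is
replaced by the least Dirichlet integral of an extension to $\R^3$. We compare
this quotient with that of $\Gamma$ by a pair of maps, following the scheme of
\cite{RS,PWZ}.

\begin{remark}
We treat straight round wires and skeletons of finite total length. For a tree
of infinite length the capacity of $W$ need not tend to zero, and our argument
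does not apply.
\end{remark}

Fractal trees are used as antennas because they respond in several bands
\cite{Pu}. For thin self-similar trees, \eqref{main} proves this behavior and
locates the bands (Example~\ref{exbands}).

In Section~\ref{secpre} we define the antenna, the function spaces and the
resonances. Section~\ref{secwire} contains the estimates near the wires. The
selfadjoint problem is analyzed in Section~\ref{secstatic}, and \eqref{main}
is proved in Section~\ref{secres}. Section~\ref{secfields} deals with currents
and scattered fields, and gives two examples.

\section{Preliminaries}\label{secpre}

\subsection{General notations}
\begin{enumerate}
\item The parameter $\eps$ is always small. The constants $c,C$, and those
implied by $\lesssim$ and $O(\cdot)$, are independent of $\eps$. They may
depend on $\Gamma$, on the $r_e$, and on the range of frequencies considered.
\item $\dot H^1$ is the completion of $C_0^\infty(\R^3)$ in the norm
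$\|\nabla u\|_{L^2}$, and $\dot H^{-1}$ is its dual. We write
$G_k(x)=e^{ik|x|}/(4\pi|x|)$.
\item The pairing $\langle\cdot,\cdot\rangle$ and all forms are bilinear.
Function spaces are real, and are complexified whenever $k$ appears.
\item For a function on $\Gamma$, $\|\cdot\|$ is the norm of $L^2(\Gamma)$.
\end{enumerate}

\subsection{The graph $\Gamma$}
The bounded set $\Gamma$ is a finite or countable union of segments $e$, of
length $|e|$, which meet only at common endpoints. As a graph it has finitely
many components. Each edge carries a number $r_e>0$.

\begin{assumption}\label{ass}
There are $c_0,\alpha\in(0,1)$ with the following properties.
\begin{enumerate}
\item $c_0|e|\le r_e\le|e|/c_0$.
\item Two edges with a common vertex form an angle of at least $c_0$, and the
ratio of their lengths is at least $c_0$.
\item If $e,e'$ have no common vertex, then $\dist(e,e')\ge c_0(|e|+|e'|)$.
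\item $\sum_{e\subset B}|e|^{1-\alpha}\le t^{1-\alpha}/c_0$ for every ball $B$
of radius $t$.
\end{enumerate}
\end{assumption}

Every finite graph satisfies these assumptions. In general they imply that the
degrees are bounded and that the total length is finite. They also imply that a
ball of radius $t$ meets a bounded number of edges of length at least $ct$.

\begin{example}\label{extree}
Take a segment (the trunk) and $b$ similarities with ratios $\delta_i$, each
of which maps the bottom of the trunk to its top. Let $\Gamma$ be the union of
the trunk and its images under all compositions, and let $r_e=|e|$. Suppose
that $\sum\delta_i<1$, and that the trunk and the closures of the $b$ main
subtrees meet pairwise only at the top of the trunk. Then (2) and (3) follow by
compactness and scaling. For (4), choose $\alpha$ with
$\sum\delta_i^{1-\alpha}<1$, and assign to each $e\subset B$ its earliest
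ancestor (possibly itself) of length at most $2t$. These ancestors lie within
distance $Ct$ of $B$ and, apart from the trunk, are longer than $ct$. So their
number is bounded, and each of their subtrees contributes $O(t^{1-\alpha})$.
\end{example}

Let $H^1(\Gamma)$ consist of the continuous functions $f$ that belong to $H^1$
on each edge and satisfy $\|f\|+\|f'\|<\infty$. Since the total length is
finite, it embeds compactly in $L^2(\Gamma)$ (cf.\ \cite{Car}). Problem
\eqref{graph} is understood as
\begin{equation}\label{weak}
\int_\Gamma f'h'=\omega^2\int_\Gamma fh\qquad\text{for all }h\in H^1(\Gamma).
\end{equation}
Its eigenvalues $\omega^2$, repeated with multiplicity, are denoted by
$\mu_1\le\mu_2\le\cdots$. We write $\nG f=f'\,\mathbf t_e$, where
$\mathbf t_e$ is the unit tangent of $e$.

Let $\cS$ be the space of functions on $\Gamma$, with no condition at the
vertices, for which
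$$\|h\|_\cS^2=\sum_e\int_e\big(h^2+|e|^2h'^2\big)<\infty .$$
Then $\sum_e|e|\sup_eh^2\lesssim\|h\|_\cS^2$. If $f$ is an eigenfunction, then
$f$ and the components of $\nG f$ belong to $\cS$.

\subsection{The $\eps$-inflated graph}
\begin{enumerate}
\item We put $a_e=\eps r_e$, $W_e=\{x:\dist(x,e)<a_e\}$ and $W=\bigcup_eW_e$.
For a vertex $v$ we put $r_v=\min_{e\ni v}r_e$.
\item Near $e$ we use the arclength $s\in[0,|e|]$ and the distance $\rho$ from
the axis. Functions of $s$ are continued as constants to the two
hemispherical caps of $W_e$.
\item For a point of $e$, $d$ denotes its distance from the nearer endpoint of
$e$. By Assumptions~\ref{ass},
\begin{equation}\label{sep}
|x-y|\gtrsim d(x)+d(y)\qquad\text{for $x,y$ on different edges.}
\end{equation}
\item The \emph{spindle} of $e$ is $S_e=\{0<s<|e|,\ \rho<c_1d(s)\}$. We fix
$c_1$ so small that the spindles are disjoint, and the part of $S_e$ where
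$d\ge\sqrt\eps|e|$ meets no wire other than $W_e$.
\item The cutoff $\zeta$ on $e$ equals $0$ for $d\le\sqrt\eps|e|$, equals $1$
for $d\ge2\sqrt\eps|e|$, and is linear in between. We put
$\Lambda=\log(c_1d/a_e)$. On the support of $\zeta$,
\begin{equation}\label{Lam}
\Lambda\ge L/3,\qquad|\Lambda-L|\lesssim\log(|e|/d),\qquad
d|\Lambda'|+d|\zeta'|\lesssim1 .
\end{equation}
\item The \emph{lift} $h^\sharp$ of a function $h$ on $\Gamma$ is the function
on $W$ that equals $\zeta(s)h(s)$ on each $W_e$.
\item For a function $u$ on $\R^3$, $\bar u(s,\rho)$ is its mean over the
circle with coordinates $s,\rho$. We abbreviate $\bar u(s)=\bar u(s,a_e)$, and
denote by $\hat u(s)$ the mean over the disc bounded by this last circle.
\end{enumerate}

\subsection{Function spaces}\label{secspaces}
The space $\cV$ of \emph{potentials} consists of the restrictions to $W$ of
functions in $\dot H^1$. It is a Hilbert space with the norm
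$$\|u\|_W^2=\frac L{2\pi}\inf\Big\{\int_{\R^3}|\nabla U|^2:\
U\in\dot H^1,\ U=u\text{ in }W\Big\}.$$
The space $\cC$ of \emph{charges} is the closure of $C_0^\infty(W)$ in
$\dot H^{-1}$, with the norm
$$\|\sigma\|_*^2=\frac{2\pi}L\langle G_0*\sigma,\sigma\rangle .$$
It is the annihilator of the functions that vanish in $W$, and so it is the
dual of $\cV$. The Riesz map $\iota:\cV\to\cC$, defined by
$\langle\iota u,v\rangle=(u,v)_W$, is unitary, and
\begin{equation}\label{riesz}
\iota^{-1}\sigma=\frac{2\pi}L\,(G_0*\sigma)|_W .
\end{equation}
We use the same notations for vector fields, summing over the components.

The space $\cJ$ of \emph{currents} is the closure of $C_0^\infty(W)^3$ in the
norm $\|J\|_\cJ^2=\|J\|_*^2+\|\dv J\|_*^2$. Thus $\dv$ is a closed, densely
defined operator from $\cC^3$ to $\cC$ with domain $\cJ$. Its adjoint is
$\iota\varphi\mapsto-\iota\nabla\varphi$, where $\varphi$ ranges over
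$$\cD=\{\varphi\in\cV:\nabla\varphi\in\cV^3\},\qquad
\|\varphi\|_\cD^2=\|\varphi\|_W^2+\|\nabla\varphi\|_W^2 .$$
The \emph{quasi-static operator} $A$ is the selfadjoint operator in $\cV$
associated with the form $\|\nabla\varphi\|_W^2$ on $\cD$. In other words,
$\iota A\iota^{-1}=\dv\dv^*$.

\subsection{Maxwell's equations outside $W$}
We use the standard weak form of \eqref{maxwell}. The field $E$ belongs to
$H_{\rm loc}(\curl;\R^3)$, vanishes in $W$, and satisfies
\begin{equation}\label{weakM}
\int_{\R^3}\big(\curl E\cdot\curl F-k^2E\cdot F\big)=0
\end{equation}
for all compactly supported $F\in H(\curl;\R^3)$ that vanish in $W$. For a
finite graph, $W$ is Lipschitz and this is the usual boundary condition. For
an infinite graph we take it as the definition (compare \cite{CH}).

Define $J$ by $k^2J=\curl\curl E-k^2E$. The dual of $H(\curl;\R^3)$ consists
of the fields in $H^{-1}$ whose divergence is in $H^{-1}$. So, by the
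Hahn--Banach theorem, \eqref{weakM} says exactly that $J\in\cJ$. The field is
\emph{outgoing} if it equals
$$E_k[J]=k^2G_k*J+\nabla G_k*\dv J .$$
The field $E_k[J]$ vanishes in $W$ if and only if $\tau_k(J,\cdot)=0$ on
$\cJ$, where
\begin{equation}\label{tau}
\tau_k(J,J')=\frac{2\pi}L\Big[\langle G_k*\dv J,\dv J'\rangle
-k^2\langle G_k*J,J'\rangle\Big]=-\frac{2\pi}L\langle E_k[J],J'\rangle .
\end{equation}
Let $T(k)$ be the operator in $\cJ$ that represents $\tau_k$. The resonances
are the points $k\neq0$ where $T(k)$ has a kernel. Their multiplicity is taken
in the sense of Gohberg and Sigal \cite{GS}. When a Schur complement reduces
$T(k)$ to a finite matrix, it is the order of the zero of the determinant.

\section{Behavior of functions near the wires}\label{secwire}

The first lemma controls the interaction between different edges.

\begin{lemma}\label{lemK}
The kernel $\cK(x,y)=(|x-y|+d(x)+d(y))^{-1}$ defines a bounded operator in
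$L^2(\Gamma)$.
\end{lemma}

\begin{proof}
We have $\int_{\Gamma\cap B(x,t)}d^{-\alpha}\lesssim t^{1-\alpha}$. Indeed,
the edges shorter than $t$ are covered by Assumptions~\ref{ass}(4). The longer
ones are bounded in number, and each contributes $O(t^{1-\alpha})$. Summing
over the radii $t=2^nd(x)$, $n\geq0$, gives
$\int_\Gamma\cK(x,y)d(y)^{-\alpha}\,dy\lesssim d(x)^{-\alpha}$. The Schur test
completes the proof.
\end{proof}

\begin{lemma}\label{lemtrace}
For $u\in\dot H^1$ we have
\begin{enumerate}
\item $\|\hat u\|^2\le(1+C/L)\|u\|_W^2$;
\item $\int_e|\bar u-\hat u|^2\lesssim\int_{W_e}|\nabla u|^2$ and
$\|\bar u\|\lesssim\|u\|_W$;
\item $\sum_ea_e^{-2}\int_{W_e}u^2\lesssim\|u\|_W^2$;
\item $\int_\Gamma\bar u(s,c_1d(s))^2\,ds\lesssim\int_{\R^3}|\nabla u|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1)--(3) we may assume that $u$ is the minimal extension of $u|_W$. Given
$q\in L^2(\Gamma)$, spread the mass $q(x)\,dx$ uniformly over the transversal
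disc of radius $t(x)$ at $x$. The squared $\dot H^{-1}$-norm of the resulting
measure is $\iint q(x)q(y)K(x,y)$, where $K$ is the mean of $G_0$ over the two
discs. The potential of a unit mass on a disc of radius $t$ is $O(1/t)$
everywhere. Hence
$$0\le K(x,y)\lesssim\big(|x-y|+t(x)+t(y)\big)^{-1}.$$

Take $t=a_e$. For points on the same edge we also have
$K\le(4\pi|x-y|)^{-1}$, and therefore $\int_eK(x,y)\,dy\le L/2\pi+C$. For
points on different edges, $K\lesssim\cK$ by \eqref{sep}. So $K$ has norm at
most $L/2\pi+C$ in $L^2(\Gamma)$, and (1) follows by duality.

In a planar disc of any radius, the squared difference between the mean over
the disc and the mean over its boundary is bounded by a constant times the
Dirichlet integral. This gives (2). Part (3) follows from (1) and the
Poincar\'e inequality on the cross sections and near the caps.

Finally take $t=c_1d$. Then $K\lesssim\cK$ everywhere, which proves (4) for
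the means over discs. The discs lie in the disjoint spindles, so we may pass
to their boundaries as in (2).
\end{proof}

We need two ways of extending a function from $W$. The first loses a factor
$L$, and will be applied only to very small remainders.

\begin{lemma}\label{lemext}
If $u\in H^1_{\rm loc}(W)$ and the right-hand side below is finite, then
$u\in\cV$ and
$$\|u\|_W^2\lesssim L\sum_e\int_{W_e}\big(|\nabla u|^2+a_e^{-2}u^2\big).$$
\end{lemma}

\begin{proof}
Fix a large constant $M$. Cover $W$ by the balls $B(v,M\eps r_v)$ about the
vertices, and by balls of radius $2a_e$ whose centers lie on $e$, are $a_e$
apart, and are at distance at least $M\eps r_v/2$ from each endpoint $v$. The
doubled balls $2B$ have bounded overlap. A doubled ball of the second kind
meets only one wire.

Each set $W\cap2B$ is a union of convex sets that contain a common ball of
radius comparable to that of $B$. It is thus star-shaped with respect to that
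ball. After scaling, these sets are uniformly Lipschitz, so they have
uniformly bounded $H^1$-extension operators \cite[Chapter VI]{St}. Glue the
extensions by a partition of unity subordinate to the balls $2B$.
\end{proof}

The second extension has the correct constant. For a function $h$ on $\Gamma$
that vanishes where $d\le\sqrt\eps|e|$, put
\begin{equation}\label{psi}
\psi[h]=\frac{h(s)}{2\pi}\log\frac{c_1d(s)}{\max(\rho,a_e)}\quad
\text{in each }S_e,\qquad\psi[h]=0\quad\text{elsewhere}.
\end{equation}
It equals $\Lambda h/2\pi$ in $W_e$, and in $S_e$ it satisfies
\begin{equation}\label{dspsi}
|\partial_s\psi[h]|\lesssim\Big(|h'|+\frac{|h|}d\Big)
\Big(1+\log\frac{c_1d}\rho\Big).
\end{equation}
For a function $\varphi$ on $W$ we write
$$\cE_e(\varphi)=a_e^{-2}\int_{W_e}|\nabla\varphi|^2,\qquad
\cE(\varphi)=\sum_e\cE_e(\varphi).$$

\begin{lemma}\label{lemlift}
\begin{enumerate}
\item Let $h$ be locally in $H^1$ inside each edge. Then
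$$\|h^\sharp\|_W^2\le\int_\Gamma\frac L\Lambda\,\zeta^2h^2
+\frac CL\int_\Gamma\big(h^2+d^2h'^2\big).$$
In particular, $\|h^\sharp\|_W^2\le\|h\|^2+CL^{-1}\|h\|_\cS^2$ for $h\in\cS$.
\item If $\varphi\in H^1_{\rm loc}(W)$ and
$\|\hat\varphi\|^2+\cE(\varphi)<\infty$, then $\varphi\in\cV$, and
$$\|\hat\varphi\|_\cS^2\lesssim\|\hat\varphi\|^2+\cE(\varphi),\qquad
\|\varphi-\hat\varphi^\sharp\|_W^2\lesssim
L\sqrt\eps\,\big(\|\hat\varphi\|^2+\cE(\varphi)\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
1. The function $2\pi\psi[\zeta h/\Lambda]$ extends $h^\sharp$. Its
transversal derivatives have energy $2\pi\int\zeta^2h^2/\Lambda$. By
\eqref{dspsi} and \eqref{Lam}, its $s$-derivative has energy
$O(L^{-2})\int(h^2+d^2h'^2)$. The second assertion follows from
$L/\Lambda\le1+CL^{-1}\log(|e|/d)$.

2. We have $\int_e\hat\varphi'^2\lesssim\cE_e(\varphi)$, which gives the first
bound. The Poincar\'e and trace inequalities, on the cross sections and near
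the caps, give
$\int_{W_e}|\varphi-\hat\varphi|^2\lesssim a_e^4\,\cE_e(\varphi)$. In $W_e$,
the function $u=\varphi-\hat\varphi^\sharp$ equals
$(\varphi-\hat\varphi)+(1-\zeta)\hat\varphi$. Hence
$$\int_{W_e}\big(|\nabla u|^2+a_e^{-2}u^2\big)\lesssim
a_e^2\,\cE_e(\varphi)+\sqrt\eps\,|e|\sup_e\hat\varphi^2 .$$
Sum over $e$ and apply Lemma~\ref{lemext}.
\end{proof}

\begin{corollary}\label{corcap}
We have $\|u\|_W\lesssim\|u\|_{H^2(\R^3)}$ and
$\|\sigma\|_{H^{-2}(\R^3)}\lesssim\|\sigma\|_*$. For every fixed
$w\in\dot H^1$, $\|w\|_W=o(\sqrt L)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemlift}, $\|1\|_W\lesssim1$. So there is $\chi\in\dot H^1$ with
$\chi=1$ in $W$ and $\|\nabla\chi\|_{L^2}\lesssim L^{-1/2}$. By Sobolev's
inequalities,
$$\|\nabla(\chi u)\|_{L^2}\le\|\nabla\chi\|_{L^2}\|u\|_{L^\infty}
+\|\chi\|_{L^6}\|\nabla u\|_{L^3}\lesssim L^{-1/2}\|u\|_{H^2}.$$
This is the first estimate, and the second is its dual. The last assertion
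follows by approximating $w$ in $\dot H^1$ by functions in $C_0^\infty(\R^3)$.
\end{proof}

To $g\in\cS$ we associate the charge $\sigma_g$ on the surface of the wires,
$$\langle\sigma_g,u\rangle=\int_\Gamma\zeta g\,\bar u .$$
It belongs to $\cC$ by Lemma~\ref{lemtrace}(2).

\begin{lemma}\label{lemB}
For $g,h\in\cS$ the limit
$$B(g,h)=\lim_{\eps\to0}\Big[\iint^{(\eps)}G_0(x-y)g(x)h(y)\,dx\,dy
-\frac L{2\pi}\int_\Gamma gh\Big]$$
exists. There is an absolute constant $c_*$ such that
$$\langle G_0*\sigma_g,\sigma_h\rangle=
\Big(\frac L{2\pi}+c_*\Big)\int_\Gamma gh+B(g,h)+o(1).$$
\end{lemma}

\begin{proof}
The integral over pairs of different edges converges absolutely, by
\eqref{sep} and Lemma~\ref{lemK}. On a single edge write
$h(s')=h(s)+(h(s')-h(s))$. The first term contributes
$$\frac1{4\pi}\int_egh\,\Big(\log_+\frac s{a_e}+\log_+\frac{|e|-s}{a_e}\Big)
=\frac L{2\pi}\int_egh+\frac1{4\pi}\int_egh\,\log\frac{s(|e|-s)}{r_e^2}
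+O\big(\eps|e|\sup_e|gh|\big).$$
The second term gives an absolutely convergent integral, since
$|h(s')-h(s)|\le|s-s'|^{1/2}\|h'\|_{L^2(e)}$. Apart from the term containing
$L$, all these contributions are dominated by a sequence that is summable over
$e$, because $g,h\in\cS$. Thus $B$ exists.

The quantity $\langle G_0*\sigma_g,\sigma_h\rangle$ is the double integral of
$\zeta g$ and $\zeta h$ against the mean of $G_0$ over two circles. For points
of different edges in the support of $\zeta$, this mean is $O(\cK)$ and tends
pointwise to $G_0(x-y)$. So this part converges by dominated convergence. On a
single edge, with $t=s-s'$ and $a=a_e$, the mean is
$$\frac1{8\pi^2}\int_0^{2\pi}\frac{d\theta}{\sqrt{t^2+4a^2\sin^2(\theta/2)}}
=\frac{\mathbf 1_{|t|>a}}{4\pi|t|}+\frac1a\,\kappa\Big(\frac ta\Big),$$
where $\kappa\in L^1(\R)$ is a fixed function. After summation over $e$, the
last term contributes $c_*\int gh+o(1)$ with $c_*=\int\kappa$. In the other
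term we may drop $\zeta$, at the cost of $O(L\sqrt\eps)$.
\end{proof}

The next lemma is the main estimate of this section. Lemma~\ref{lemlift} alone
would determine the eigenvalues up to $O(1/L)$. The error $o(L^{-1/2})$ below
is what allows us to compute the term of order $1/L$.

\begin{lemma}\label{lemkey}
For fixed $g,h\in\cS$,
\begin{gather}
\|\iota g^\sharp-\sigma_g\|_*=o(L^{-1/2}),\label{key1}\\
(g^\sharp,h^\sharp)_W=\Big(1-\frac{2\pi c_*}L\Big)\int_\Gamma gh
-\frac{2\pi}LB(g,h)+o\Big(\frac1L\Big).\label{key2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\psi=\psi[\zeta g]$. Integrating in $\rho$, we obtain for $u\in\dot H^1$
$$\int_{\R^3}\nabla\psi\cdot\nabla u=\langle\sigma_g,u\rangle
-\int_\Gamma\zeta g\,\bar u(s,c_1d(s))\,ds
+\sum_e\int_{S_e}\partial_s\psi\,\partial_su .$$
The last two terms are functionals of $u$ that converge \emph{in norm} as
$\eps\to0$. For the first of them this follows from Lemma~\ref{lemtrace}(4),
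since $\zeta g\to g$ in $L^2(\Gamma)$. For the second, $\partial_s\psi$
converges almost everywhere. By \eqref{dspsi} it is dominated by
$C(|g'|+|g|/d)(1+\log(c_1d/\rho))$, which is square integrable over the union
of the spindles.

Therefore $\psi=G_0*\sigma_g+w_\eps$, where $w_\eps$ converges in $\dot H^1$.
By Corollary~\ref{corcap}, $\|w_\eps\|_W=o(\sqrt L)$. Restricting to $W$ and
using \eqref{riesz}, we get
$$g^\sharp-\iota^{-1}\sigma_g=\frac1L\big((L-\Lambda)g\big)^\sharp
+\frac{2\pi}L\,w_\eps|_W .$$
The function $L-\Lambda=\log(r_e/c_1d)$ does not depend on $\eps$, and
Lemma~\ref{lemlift}(1) shows that $\|((L-\Lambda)g)^\sharp\|_W\lesssim1$. This
proves \eqref{key1}.

Expanding $(\iota g^\sharp-\sigma_g,\iota h^\sharp-\sigma_h)_*=o(1/L)$, we find
$$(g^\sharp,h^\sharp)_W=2\int_\Gamma\zeta^2gh-(\sigma_g,\sigma_h)_*+o(1/L).$$
Since $\int\zeta^2gh=\int gh+O(\sqrt\eps)$, \eqref{key2} follows from
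Lemma~\ref{lemB}.
\end{proof}

\section{$\eps$-dependent estimates for the quasi-static eigenvalues}
\label{secstatic}

We compare $A$ with the Laplacian on $\Gamma$ by means of two linear maps.

\subsection{The mapping $Q$ from $\Gamma$ to $W$}
Let $f$ be a finite linear combination of eigenfunctions of $\Gamma$. Define
$F$ on each edge by
$$F(0)=f(0),\qquad F'=\zeta\,(f'+\beta_e),\qquad
\beta_e=\int_e(1-\zeta)f'\Big/\int_e\zeta .$$
Then $F$ is constant near each vertex, and agrees there with the value of $f$
at that vertex. So the formula $Qf=F(s)$ on $W_e$ defines a function on $W$.

\begin{lemma}\label{lemQ}
We have $Qf\in\cD$ and
$\|Qf-f^\sharp\|_W+\|\nabla Qf-(\nG f)^\sharp\|_W=O(\eps^{1/5})$.
\end{lemma}

\begin{proof}
Since $|\beta_e|\lesssim\sqrt\eps\sup_e|f'|$, we have
$\|F-f\|_\cS=O(\eps^{1/4})$ and $\cE(Qf)\lesssim1$. Also $\widehat{Qf}=F$, so
Lemma~\ref{lemlift} gives the bound for the first term. The function
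$\nabla Qf-(\nG f)^\sharp$ is the lift of the edgewise constant field
$\beta_e\mathbf t_e$, whose norm in $\cS$ is $O(\sqrt\eps)$.
\end{proof}

\subsection{The mapping $P$ from $W$ to $\Gamma$}
Let $\varphi\in\cD$. For a vertex $v$, let $\varphi_v$ be the mean of
$\varphi$ over $B(v,\eps r_v)$. On each edge, let $P\varphi$ be the sum of
$\hat\varphi$ and an affine function, chosen so that $P\varphi(v)=\varphi_v$
at both endpoints.

\begin{lemma}\label{lemP}
For $\varphi\in\cD$ we have $P\varphi\in H^1(\Gamma)$, and
\begin{enumerate}
\item $\cE(\varphi)\lesssim\|\nabla\varphi\|_W^2$ and
$\|P\varphi-\hat\varphi\|+\|(P\varphi-\hat\varphi)'\|\lesssim
\sqrt\eps\,\|\nabla\varphi\|_W$;
\item $\|(P\varphi)'\|^2\le(1+C/L)\|\nabla\varphi\|_W^2$;
\item $\|\varphi\|_W^2\le(1+C/L)\|P\varphi\|^2+CL^{-1}\|\nabla\varphi\|_W^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The first bound is Lemma~\ref{lemtrace}(3), applied to the components of
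$\nabla\varphi$. The trace and Poincar\'e inequalities on the convex set
$W_e\cap B(v,2a_e)$ give
$|\hat\varphi_e(v)-\varphi_v|^2\lesssim a_e\cE_e(\varphi)$. Hence the affine
correction has squared $H^1(e)$-norm $O(\eps\,\cE_e(\varphi))$.

2. The derivative $\hat\varphi'$ is the tangential component of the mean of
$\nabla\varphi$ over a disc. Apply Lemma~\ref{lemtrace}(1) to the components
of $\nabla\varphi$, and use part 1.

3. Write $\varphi=\hat\varphi^\sharp+(\varphi-\hat\varphi^\sharp)$, and apply
both parts of Lemma~\ref{lemlift} together with part 1.
\end{proof}

\subsection{$\Gamma$-based estimates for the spectrum of $A$}
Fix a frequency $\omega>0$ of multiplicity $p$, and a real orthonormal basis
$f_1,\dots,f_p$ of its eigenspace. Put
\begin{gather*}
Z^0_{ij}=\omega^2B(f_i,f_j)-B(\nG f_i,\nG f_j),\\
\mathfrak b(\varphi,u)=(\nabla\varphi,\nabla u)_W-\omega^2(\varphi,u)_W .
\end{gather*}
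By \eqref{weak}, $\int_\Gamma(\omega^2f_if_j-f_i'f_j')=0$. So the terms
containing $L$ cancel when Lemma~\ref{lemB} is applied to \eqref{defZ}. Thus
the limit \eqref{defZ} exists, and $Z_{ij}=Z(f_i,f_j)$ is given by
\begin{equation}\label{Zsplit}
Z_{ij}=Z^0_{ij}+\iint_{\Gamma\times\Gamma}(G_\omega-G_0)(x-y)
\big[\omega^2f_i(x)f_j(y)-\nG f_i(x)\cdot\nG f_j(y)\big].
\end{equation}

\begin{lemma}\label{lemquasi}
Uniformly in $u\in\cD$,
$$|\mathfrak b(Qf_i,u)|\le o(L^{-1/2})\|u\|_\cD,\qquad
\mathfrak b(Qf_i,Qf_j)=\frac{2\pi}LZ^0_{ij}+o\Big(\frac1L\Big).$$
\end{lemma}

\begin{proof}
The second formula follows from Lemma~\ref{lemQ} and \eqref{key2}, by the same
cancellation. For the first, let $f=f_i$ and $\|u\|_\cD=1$. By
Lemma~\ref{lemQ} and \eqref{key1},
$$\mathfrak b(Qf,u)=\int_\Gamma\zeta f'\,\bar u'
-\omega^2\int_\Gamma\zeta f\,\bar u+o(L^{-1/2}).$$
We first replace $\bar u$ by $\hat u$. By Lemma~\ref{lemtrace}(2),
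$\|\bar u-\hat u\|_{L^2(e)}\lesssim\eps|e|\,\cE_e(u)^{1/2}$. Moreover,
$\sum_e|e|^2\int_e|(\zeta f')'|^2\lesssim\eps^{-1/2}$. After an integration by
parts in the first integral, the replacement costs $O(\eps^{3/4})$.

Next we drop $\zeta$ and replace $\hat u$ by $Pu$. By Lemmas \ref{lemtrace}(1)
and \ref{lemP}, this costs $O(\eps^{1/4})$. What remains is
$\int f'(Pu)'-\omega^2\int f\,Pu$, which vanishes by \eqref{weak}.
\end{proof}

\begin{theorem}\label{thstatic}
\begin{enumerate}
\item In any fixed bounded interval, the spectrum of $A$ is discrete for small
$\eps$. For every $j$, its $j$-th eigenvalue is $\mu_j+O(1/L)$, and it equals
$0$ if $\mu_j=0$.
\item The spectral subspace of the $p$ eigenvalues near $\omega^2$ has an
orthonormal basis $\varphi_1,\dots,\varphi_p$ such that
$\|\varphi_i-Qf_i\|_\cD\to0$ and
$$(A\varphi_i,\varphi_j)_W=\omega^2\delta_{ij}
+\frac{2\pi}LZ^0_{ij}+o\Big(\frac1L\Big).$$
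\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $\lambda_j$ be the min-max values of $A$. On the span of the first $j$
eigenfunctions of $\Gamma$, Lemma~\ref{lemQ} and \eqref{key2} give
$$\|Qf\|_W^2=\|f\|^2+O(1/L)\|f\|^2,\qquad
\|\nabla Qf\|_W^2=\|f'\|^2+O(1/L)\|f\|^2 .$$
Hence $\lambda_j\le\mu_j+O(1/L)$. Now take a $j$-dimensional subspace of $\cD$
on which the Rayleigh quotient is at most $\lambda_j+1/L$. By
Lemma~\ref{lemP}(3), $\|P\varphi\|^2\ge(1-C/L)\|\varphi\|_W^2$ on it, so $P$
is injective there. Lemma~\ref{lemP}(2) then gives
$\mu_j\le\lambda_j+O(1/L)$.

The essential spectrum of $A$ lies above every $\lambda_j$, and
$\mu_j\to\infty$. This proves the discreteness. The kernel of $A$ consists of
the functions that are constant on each component of $W$, and these components
correspond to those of $\Gamma$.

2. Let $\Pi$ be the spectral projection in question, and let
$y_i=(1-\Pi)Qf_i$. By part 1, the rest of the spectrum stays at a fixed
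distance from $\omega^2$. Taking $u=\operatorname{sign}(A-\omega^2)\,y_i$ in
Lemma~\ref{lemquasi}, we obtain $\|y_i\|_\cD=o(L^{-1/2})$. Therefore
$$\mathfrak b(\Pi Qf_i,\Pi Qf_j)=\mathfrak b(Qf_i,Qf_j)-\mathfrak b(y_i,y_j)
=\frac{2\pi}LZ^0_{ij}+o\Big(\frac1L\Big).$$
The Gram matrix of the vectors $\Pi Qf_i$ tends to the identity. Multiplying
these vectors by its inverse square root gives the required basis.
\end{proof}

\section{Convergence of the resonances}\label{secres}

For an eigenfunction $f$ of frequency $\omega$ and $\theta\in\mathbb S^2$, put
$$I_f(\theta)=\int_\Gamma e^{-i\omega\theta\cdot x}\,\nG f(x)\,dx .$$

\begin{theorem}\label{thmain}
Let $\Gamma$ satisfy Assumptions~\ref{ass}, and suppose that $R>0$ is not a
frequency of $\Gamma$. For small $\eps$, the resonances of $W$ in $0<|k|<R$,
counted with multiplicity, are the following ones and no others.

For each frequency $\omega\in(0,R)$ of multiplicity $p$ there are $p$
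resonances
$$k_j=\omega+\frac{\pi z_j}{\omega L}+o\Big(\frac1L\Big),\qquad j=1,\dots,p,$$
where $z_1,\dots,z_p$ are the eigenvalues of the matrix $(Z_{ij})$, together
with the $p$ resonances $-\bar k_j$.

All the $z_j$ satisfy $\im z_j<0$. If $p=1$ and $f$ is a real normalized
eigenfunction, then
\begin{equation}\label{width}
\im k_1=-\frac1{16\pi L}\int_{\mathbb S^2}|\theta\times I_f(\theta)|^2\,d\theta
+o\Big(\frac1L\Big).
\end{equation}
\end{theorem}

The proof uses three lemmas, which are proved after it. By \eqref{tau},
\begin{equation}\label{split}
\tau_k(J,J')=(\dv J,\dv J')_*-k^2(J,J')_*+\frac{2\pi}L\,\mathfrak r_k(J,J'),
\end{equation}
where the effect of retardation is
$$\mathfrak r_k(J,J')=\langle(G_k-G_0)*\dv J,\dv J'\rangle
-k^2\langle(G_k-G_0)*J,J'\rangle .$$

\begin{lemma}\label{lemret}
On distributions supported in a fixed ball, $\langle(G_k-G_0)*\sigma,
\sigma'\rangle$ is a bounded form on $H^{-2}(\R^3)$, entire in $k$. For
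$|k|\le R$,
$$|\mathfrak r_k(J,J')|\lesssim|k|^2\,\|J\|_\cJ\|J'\|_\cJ .$$
\end{lemma}

With $\varphi_i$ as in Theorem~\ref{thstatic}, define the currents
$X_i=\iota\nabla A^{-1/2}\varphi_i$. We denote the arclength measure on
$\Gamma$ by $\delta_\Gamma$.

\begin{lemma}\label{lemX}
The $X_i$ form an orthonormal basis, in $\cC^3$, of the spectral subspace of
$\dv^*\dv$ for the eigenvalues near $\omega^2$. They satisfy
$(\dv X_i,\dv X_j)_*=(A\varphi_i,\varphi_j)_W$, and
$$X_i\to\omega^{-1}\nG f_i\,\delta_\Gamma,\qquad
\dv X_i\to-\omega f_i\,\delta_\Gamma\qquad\text{in }H^{-2}(\R^3).$$
\end{lemma}

\begin{lemma}\label{lemrad}
For every real eigenfunction $f\ne0$ of frequency $\omega>0$,
$$\im Z(f,f)=-\frac\omega{16\pi^2}\int_{\mathbb S^2}
|\theta\times I_f(\theta)|^2\,d\theta<0 .$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Let $M=\dv^*\dv$. This is a selfadjoint operator in $\cC^3$ with form domain
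$\cJ$, and its nonzero spectrum is that of $A$. The first two terms of
\eqref{split} are represented in $\cJ$ by $T_0(k)=(M-k^2)(M+1)^{-1}$. By
Lemma~\ref{lemret},
\begin{equation}\label{pert}
\|T(k)-T_0(k)\|\lesssim|k|^2/L\qquad(|k|\le R).
\end{equation}
Fix small disjoint closed discs, not containing $0$, about the points
$\pm\omega$, where $\omega$ runs over the frequencies in $(0,R)$.

\smallskip\noindent\textbf{Step 1.} Let $0<|k|\le R$ lie outside the discs. By
Theorem~\ref{thstatic}(1), $\|T_0(k)^{-1}\|\lesssim|k|^{-2}$. In view of
\eqref{pert}, $T(k)$ is invertible for small $\eps$, and
\begin{equation}\label{inv}
\|T(k)^{-1}\|\lesssim|k|^{-2}.
\end{equation}
This is uniform as $k\to0$, so the closed currents produce no resonances near
the origin.

\smallskip\noindent\textbf{Step 2.} Let $k$ lie in the disc about $\omega$.
Split $\cJ$ into the span of $X_1,\dots,X_p$ and its orthogonal complement.
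This splitting reduces $T_0(k)$, and $T_0(k)$ is uniformly invertible on the
complement. By \eqref{pert}, the corresponding block of $T(k)$ is uniformly
invertible too, and the off-diagonal blocks are $O(1/L)$. Hence the resonances
in the disc are, with multiplicity, the zeros of $\det F_\eps$, where the
Schur complement $F_\eps$ is holomorphic in $k$ and
$$F_\eps(k)_{ij}=\tau_k(X_i,X_j)+O(L^{-2}).$$
By Lemma~\ref{lemX} and Theorem~\ref{thstatic}(2), uniformly in the disc,
$$F_\eps(k)_{ij}=(\omega^2-k^2)\delta_{ij}+\frac{2\pi}L
\big(Z^0_{ij}+\mathfrak r_k(X_i,X_j)\big)+o\Big(\frac1L\Big).$$
In particular, every zero satisfies $|k-\omega|\lesssim1/L$.

\smallskip\noindent\textbf{Step 3.} Put $k=\omega+\xi/L$ with $\xi$ bounded.
By Lemmas \ref{lemret} and \ref{lemX}, $\mathfrak r_k(X_i,X_j)$ converges to
the double integral in \eqref{Zsplit}. Thus, locally uniformly in $\xi$,
\begin{equation}\label{Flim}
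L\,F_\eps(\omega+\xi/L)\longrightarrow2\pi\Big(Z-\frac{\omega\xi}\pi\Big).
\end{equation}
By Hurwitz's theorem, $\det F_\eps$ has exactly $p$ zeros in the disc, and the
corresponding values of $\xi$ tend to $\pi z_j/\omega$. The disc about
$-\omega$ is covered by the symmetry $T(-\bar k)=\overline{T(k)}$.

Finally, $Z$ is a complex symmetric matrix whose imaginary part is negative
definite by Lemma~\ref{lemrad}. Hence $\im z_j<0$, and the same lemma gives
\eqref{width}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemret}]
Convolution with $G_k$ is an entire family of maps from compactly supported
distributions in $H^{-2}$ to $L^2_{\rm loc}$. The function
$u=(G_k-G_0)*\sigma$ satisfies $-\Delta u=k^2G_k*\sigma$. By interior
regularity, $u\in H^2_{\rm loc}$, with locally uniform bounds in $k$. This
proves the first assertion.

The form vanishes at $k=0$, and its derivative there is
$\frac i{4\pi}\langle\sigma,1\rangle\langle\sigma',1\rangle$. The derivative
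vanishes as well when $\sigma=\dv J$. So both terms of $\mathfrak r_k$ are
$O(|k|^2)$ in terms of $H^{-2}$-norms, and we conclude by
Corollary~\ref{corcap}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemX}]
We have $X_i=-\dv^*\iota A^{-1/2}\varphi_i$ and
$\dv X_i=-\iota A^{1/2}\varphi_i$. The first two assertions thus follow from
the polar decomposition of $\dv^*$.

On the span of the $\varphi_i$ we have $A=\omega^2+O(1/L)$. So, by
Theorem~\ref{thstatic}(2), Lemma~\ref{lemQ} and \eqref{key1},
$$\|X_i-\omega^{-1}\sigma_{\nG f_i}\|_*+\|\dv X_i+\omega\sigma_{f_i}\|_*\to0 .$$
By Corollary~\ref{corcap}, the same holds in $H^{-2}$. Finally,
$\sigma_g\to g\,\delta_\Gamma$ in $H^{-2}$ for $g\in\cS$, because $H^2(\R^3)$
embeds in $C^{1/2}(\R^3)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemrad}]
Taking $h=e^{-i\omega\theta\cdot x}$ in \eqref{weak} gives
$|\theta\cdot I_f(\theta)|=\omega\,|\int_\Gamma e^{-i\omega\theta\cdot x}f|$.
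The formula now follows from \eqref{Zsplit} and the identity
$$\im G_\omega(x)=\frac\omega{16\pi^2}\int_{\mathbb S^2}
e^{i\omega\theta\cdot x}\,d\theta .$$

Suppose that $\theta\times I_f(\theta)\equiv0$. Then the far field of
$H=\curl G_\omega*(\nG f\,\delta_\Gamma)$ vanishes. By Rellich's lemma
\cite[Chapter 2]{CK}, an outgoing solution of the Helmholtz equation with zero
far field vanishes outside a ball, so this holds for $H$.

Removing finitely many edges from $\Gamma$ leaves finitely many connected
pieces of arbitrarily small total length. Hence $\overline\Gamma$ has finite
one-dimensional Hausdorff measure, and its complement is connected. By
analyticity, $H=0$ in that complement. On the other hand,
$2\pi\rho\,|H|\to|f'(s)|$ as $\rho\to0$ at each interior point of an edge.
Therefore $f'=0$, which is impossible for $\omega>0$.
\end{proof}

\section{Convergence of the currents and of the scattered fields}
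\label{secfields}

Let the antenna be illuminated by a plane wave
$E^{\rm in}_k=\mathbf p\,e^{ik\theta\cdot x}$, where $k>0$ and
$\mathbf p\cdot\theta=0$. The induced current is the element $J\in\cJ$ for
which $E^{\rm in}_k+E_k[J]=0$ in $W$. The scattered field is $E_k[J]$.

\begin{theorem}\label{thfields}
\begin{enumerate}
\item Let $J_\eps$, with $\|J_\eps\|_*=1$, be a resonant current for the
resonance $k_j$ of Theorem~\ref{thmain}. Every sequence $\eps\to0$ has a
subsequence along which
$$J_\eps\to\omega^{-1}\sum_ic_i\,\nG f_i\,\delta_\Gamma
\qquad\text{in }H^{-2}(\R^3),$$
where $c$ is a unit vector and $Zc=z_jc$.
\item If $k>0$ is not a frequency of $\Gamma$, then the scattered field is
$O(1/L)$, locally uniformly outside $\overline\Gamma$.
\item If $k=\omega+\xi/L$ with $\xi\in\R$ fixed, then the scattered field
converges, locally uniformly outside $\overline\Gamma$, to $E_\omega[J_0]$,
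where
$$J_0=\frac1{\omega^2}\sum_{i,j}\Big(Z-\frac{\omega\xi}\pi\Big)^{-1}_{ij}
\Big(\int_\Gamma E^{\rm in}_\omega\cdot\nG f_j\Big)\,\nG f_i\,\delta_\Gamma .$$
This limit is nonzero unless all the integrals in the formula vanish.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By Step 2 of the proof of Theorem~\ref{thmain},
$J_\eps=\sum_ic_i^\eps X_i+O(1/L)$ in $\cJ$, where $F_\eps(k_j)c^\eps=0$ and
$|c^\eps|\to1$. Pass to a convergent subsequence, and use \eqref{Flim} and
Lemma~\ref{lemX}.

2. By \eqref{tau}, the induced current solves
$$\tau_k(J,J')=\frac{2\pi}L\langle E^{\rm in}_k,J'\rangle
\qquad\text{for all }J'\in\cJ .$$
By Corollary~\ref{corcap}, the right-hand side is a functional of norm
$O(1/L)$. So \eqref{inv} gives $\|J\|_\cJ=O(1/L)$. Away from
$\overline\Gamma$, the field is controlled by $\|J\|_{H^{-2}}$.

3. The Schur reduction gives $J=\sum_ic_iX_i+O((1+|c|)/L)$, where
$$\big(L\,F_\eps(k)c\big)_j=2\pi\langle E^{\rm in}_k,X_j\rangle+O(1/L).$$
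The limit matrix in \eqref{Flim} is invertible for real $\xi$, since $\im Z$
is negative definite. By Lemma~\ref{lemX}, $J\to J_0$ in $H^{-2}$. If
$J_0\ne0$, then $\curl E_\omega[J_0]$ is singular along an edge, as in the
proof of Lemma~\ref{lemrad}. So the limit field is nonzero.
\end{proof}

\begin{example}[A straight wire]
Let $\Gamma=[0,\ell]$, $\omega=n\pi/\ell$ and $f=\sqrt{2/\ell}\cos\omega s$.
The bracket in \eqref{defZ} equals $(2\omega^2/\ell)\cos\omega(s+s')$.
Integrating first along the lines $|s-s'|=t$, we find
$$Z=-\frac\omega{\pi\ell}\int_0^\ell\frac{e^{i\omega t}\sin\omega t}t\,dt .$$
Theorem~\ref{thmain} therefore gives the classical formula
$$k_n=\frac{n\pi}\ell-\frac1{2\ell L}\int_0^{2\pi n}
\frac{\sin t+i(1-\cos t)}t\,dt+o\Big(\frac1L\Big),$$
and shows that the wire has no other resonances of bounded size, apart from
the $-\bar k_n$.
\end{example}

\begin{example}[A fractal tree]\label{exbands}
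Let $\Gamma$ be the tree of Example~\ref{extree}, with $b\ge2$ branches and a
common ratio $\delta<1/b$. Let $f$ be an eigenfunction of frequency $\omega$
on $\Gamma$, with the Dirichlet condition imposed at the bottom of the trunk.
For $m\ge1$ there are $b^{m-1}$ vertices from which $b$ copies of $\Gamma$,
scaled by $\delta^m$, emanate. At one of these vertices, place multiples of
the scaled function $f$ on the $b$ copies, with coefficients of sum zero, and
extend by zero. As in Naimark and Solomyak \cite{NS}, the result solves
\eqref{weak} with frequency $\omega\delta^{-m}$.

Consequently, for each $m$ and all small $\eps$, the antenna has at least
$(b-1)b^{m-1}$ resonances within $O(1/L)$ of $\omega\delta^{-m}$. Their widths
are of exact order $1/L$. The bands thus repeat in a geometric progression
whose ratio is the inverse of the scaling factor of the tree.
\end{example}

\end{document}
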